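\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Cy}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\bd}{\,\overleftarrow{\mathrm d}}
\newcommand{\loc}{\mathrm{loc}}
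\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\allowdisplaybreaks
\title{Large Deviation Principles for the Mating of Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove a large deviation principle for the mating of trees as
$\gamma\downarrow0$, for the unit-length quantum disk explored by radial
space-filling SLE. It holds jointly for the Liouville field, the Loewner
chain, and the occupation measure and current of the boundary length
Brownian motion. The rate function is finite only on the graph of an explicit
map: the surface is recovered from the Brownian data by solving a linear
Beltrami equation. We deduce a deterministic mating of trees. It is a
bijection under which Dirichlet energy plus Loewner--Kufarev energy equals the
Brownian action. The main step is an exact transport identity for quantum
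length, which combines It\^o integrals running forward in capacity time and
backward in quantum time.
\end{abstract}

\tableofcontents

\section{Introduction}

Liouville quantum gravity with parameter $\gamma\in(0,2)$ equips a planar
domain with the random area $e^{\gamma h}d^2z$ and length
$e^{\gamma h/2}|dz|$, where $h$ is a variant of the Gaussian free field; see
\cite{BP}. The mating-of-trees theorem of Duplantier--Miller--Sheffield
\cite{DMS} encodes such a surface, together with an independent space-filling
SLE curve, by a planar Brownian motion. The Brownian motion records the lengths
of the two sides of the explored region, and it determines the surface. This
last statement is one of measurability. It provides no formula for the
conformal structure in terms of the Brownian path.

As $\gamma\downarrow0$ the surface becomes classical, and one can ask what the
encoding turns into. Fan--Tu \cite{FT} use the Brownian description to prove a
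large deviation principle (LDP) for one observable, the area of a two-pointed
quantum disk. We prove an LDP for the encoding itself. At this scale the mating
of trees becomes explicit. Two functionals of the Brownian path give the
coefficients of a Riemannian metric, and the quantum surface is the
uniformization of that metric.

We work with the radial mating of trees of Ang--Yu \cite{AY}. Throughout,
$\gamma$ is small and
\[
 \lambda=\frac{\gamma^2}{4},\qquad \theta=\pi\lambda,\qquad
 \vartheta=2\tan\frac\theta2\sim\theta,\qquad \kappa=\frac{16}{\gamma^2}.
\]
All LDPs have speed $\theta^{-1}=4/(\pi\gamma^2)$.

\subsection{Relation to earlier work}

Large deviations are known for the separate ingredients. For Liouville fields
the rate is the Liouville action; see Lacoin--Rhodes--Vargas \cite{LRV} and,
for unit-area quantum disks, Fan--Tu \cite{FT2}. For radial SLE$_\kappa$ as
$\kappa\to\infty$ the rate is the Loewner--Kufarev energy, by Ang--Park--Wang
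\cite{APW}. Di--Holden--Tu--Yu \cite{DHTY} study the $\gamma\downarrow0$ limit
of the modulus in an annular mating of trees.

The closest work is that of Viklund--Wang \cite{VW1,VW2}. They prove that a
measure of finite Loewner--Kufarev energy generates a foliation by
Weil--Petersson quasicircles, and that its energy is the Dirichlet energy of the
winding of the leaves. They present their identities as finite-energy analogues
of the mating of trees, and on this basis they predicted the theorem later
proved in \cite{AY}. Their results are deterministic and do not involve the
boundary length process; the link with the mating of trees is a heuristic
dictionary.

We identify the finite-energy counterpart of the boundary length process and
prove that it determines the surface. We also prove that this deterministic
correspondence is the large deviation limit of the random one. The LDP is
obtained for the radial disk only. We do not treat spheres, cones or the
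two-pointed disks of \cite{FT}, and we make no claim about the quantum distance
function.

\subsection{Main results}

Let $\T=\R/\Z$ and $e_j(x)=e^{2\pi ijx}$. We identify the punctured unit disk
with the half-cylinder $\Cy=\{w=x+iy:x\in\T,\ y>0\}$ through $z=e^{2\pi iw}$,
and write $\mathrm dw$ for Lebesgue measure on $\Cy$.

Consider the unit-length quantum disk of \cite{AY}, whose definition is recalled
in Section~\ref{sec:inputs}. Let $\sigma_\gamma$ be $\gamma/2$ times its field,
so that its area measure $\mu_\gamma$ is formally $e^{2\sigma_\gamma}\dd w$. Let
$\eta$ be an independent radial SLE$_\kappa$ from $0$ to $i\infty$ with driving
function $W$. Let $\rho_\gamma$ be the occupation measure of $(t,W_t)$ on
$[0,\infty)\times\T$; it determines $\eta$.

As functions of the quantum area $\tau$ covered by $\eta$, the changes $L$ and
$R$ in the left and right boundary lengths form a correlated Brownian motion.
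It runs until the total length $\ell_\gamma=1+L+R$ vanishes. Put
\begin{equation}\label{eq:encoding}
 \mathrm ds=\frac{\mathrm d\tau}{\ell_\gamma^2},\qquad
 \mathrm d\beta=\frac{\mathrm d\ell_\gamma}{\ell_\gamma},\qquad
 \mathrm d\xi=\frac{\mathrm d(L-R)}{2\ell_\gamma}.
\end{equation}
In the clock $s\in[0,\infty)$, the processes $\beta$ and $\xi$ are independent
Brownian motions from zero with variance rates $2\vartheta$ and $2/\vartheta$.
Thus $\beta$ is slow and $\xi$ is fast. The relevant functionals are the
\emph{occupation measure} and the \emph{current},
\[
 b_\gamma(\phi)=\int_0^\infty\phi(s,\xi_s)\dd s,\qquad
 a_\gamma(\phi)=\int_0^\infty\phi(s,\xi_s)\dd\beta_s,
\]
for test functions $\phi(s,\zeta)$ on $[0,\infty)\times\T$.

We regard $\sigma_\gamma$ as an element of $H^{-1}_\loc(\Cy)$. The measures
$\rho_\gamma$ and $b_\gamma$ lie in the compact space $\mathcal N$ of measures on
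$[0,\infty)\times\T$ with Lebesgue time marginal, with the vague topology. We
regard $a_\gamma$ as the family of continuous paths
$s\mapsto a_\gamma(\one_{[0,s]}e_j)$, $j\in\Z$, each with the locally uniform
topology. Identifying measures with their densities, define
\[
 \cD(\sigma)=\int_\Cy|\nabla\sigma|^2\dd w,\qquad
 \cS(\rho)=\int_0^\infty\!\!\int_\T\frac{\rho_x^2}{\rho}\dd x\dd t,\qquad
 \cE(a,b)=\int_0^\infty\!\!\int_\T\frac{a^2+b_\zeta^2}{b}\dd\zeta\dd s .
\]
Here $\rho_x^2/\rho$ means $4(\partial_x\sqrt\rho)^2$, and likewise for $b$. Each
energy is infinite when the densities or derivatives do not exist, and
$\cE<\infty$ requires $a=0$ a.e.\ on $\{b=0\}$. Up to a constant, $\cS$ is the
Loewner--Kufarev energy. A \emph{finite-energy surface} is a pair
$(\sigma,\rho)$ with $\cD(\sigma)+\cS(\rho)<\infty$ and $\int_\T e^\sigma\dd x=1$.
Its \emph{leaves} are the boundaries of the domains of the Loewner chain driven
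by $\rho$.

For $\cE(a,b)<\infty$ define $\ell(s)$ and $A(s,\zeta)$ by
\[
 \ell(s)=\exp\int_0^s\!\!\int_\T a,\qquad
 A_\zeta=a-\int_\T a\dd\zeta,\qquad \int_\T A\dd\zeta=0 .
\]
We look for a continuous $F:[0,\infty)\times\R\to\mathbb C$, in $W^{1,2}$ on
bounded sets, such that
\begin{equation}\label{eq:beltrami}
 \begin{gathered}
 F_s=(-A+ib)F_\zeta,\qquad F(s,\zeta+1)=F(s,\zeta)+1,\qquad
 F(0,\R)\subset\R,\quad F(0,0)=0,\\
 \|F_\zeta(s,\cdot)-1\|_{L^2(\T)}\ \text{is bounded and tends to $0$ as }s\to\infty.
 \end{gathered}
\end{equation}
This Beltrami equation is degenerate, since $b$ may vanish on open sets.

\begin{theorem}[Deterministic mating of trees]\label{thm:det}
If $\cE(a,b)<\infty$, then \eqref{eq:beltrami} has a unique solution $F$. There
is a unique finite-energy surface $(\sigma,\rho)=:\mathsf M(a,b)$ whose leaves
are the curves $F(s,\T)$, $s\ge0$, and for which
\begin{equation}\label{eq:push}
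 e^{2\sigma}\dd w=F_*(\ell^2b\dd s\dd\zeta).
\end{equation}
The map $\mathsf M$ is a bijection from $\{\cE<\infty\}$ onto the set of
finite-energy surfaces, and
\begin{equation}\label{eq:identity}
 \cD(\sigma)+\cS(\rho)=\cE(a,b).
\end{equation}
\end{theorem}

\begin{theorem}[Large deviations of the mating of trees]\label{thm:ldp}
As $\gamma\downarrow0$, the quadruple
$(\sigma_\gamma,\rho_\gamma,a_\gamma,b_\gamma)$ satisfies an LDP with speed
$\theta^{-1}$ and good rate function
\[
 I(\sigma,\rho,a,b)=
 \begin{cases}
 \frac14\cE(a,b),&\cE(a,b)<\infty\text{ and }(\sigma,\rho)=\mathsf M(a,b),\\
 +\infty,&\text{otherwise.}
 \end{cases}
\]
\end{theorem}

The same formulas describe the area measure and the space-filling curve, on
every event that is not superexponentially unlikely.

\begin{theorem}[The curve and the area measure]\label{thm:curve}
Let $E_\gamma$ be events with $\liminf\theta\log\PP(E_\gamma)>-\infty$. Suppose
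that $(a_\gamma,b_\gamma)\to(a,b)$ in probability under
$\PP(\,\cdot\mid E_\gamma)$. Then $\cE(a,b)<\infty$. Under the same laws, in
probability, $(\sigma_\gamma,\rho_\gamma)$ converges to
$(\sigma,\rho)=\mathsf M(a,b)$, the measure $\mu_\gamma$ converges to
$e^{2\sigma}\dd w$ weakly on each set $\{y\le H\}$, and
\begin{equation}\label{eq:curve}
 \int_0^S\dist\big(\eta(s),F(s,\xi_s)\big)\dd s\longrightarrow0
 \qquad\text{for every }S,
\end{equation}
where $\eta$ is parametrized by the clock $s$.
\end{theorem}

\subsection{The limiting geometry}

Equations \eqref{eq:beltrami} and \eqref{eq:push} say that $F$ uniformizes the
metric
\begin{equation}\label{eq:metric}
 \ell^2\big[(\mathrm d\zeta-A\dd s)^2+b^2\dd s^2\big].
\end{equation}
Informally, $\zeta$ is normalized length along the frontier, and $\xi$ is the
position of the tip. In a time $\mathrm ds$ the tip visits the whole frontier
many times. Near $\zeta$ it covers the area $\ell^2b\dd s\dd\zeta$ and adds the
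length $\ell a\dd s\dd\zeta$. These two facts dictate \eqref{eq:metric}. For
smooth data, $a/(\ell b)$ and $b_\zeta/(\ell b)$ are, up to sign, the geodesic
curvatures of the leaves and of their orthogonal trajectories. So $\cE$ is the
integral of the two squared curvatures against area.

\subsection{The transport identity}

The LDPs for $(\sigma_\gamma,\rho_\gamma)$ and for $(a_\gamma,b_\gamma)$
separately are not difficult. The problem is to couple them, and in particular
to show that the current $a_\gamma$ is visible in the geometry. It is a
stochastic integral, and it accumulates over about $\theta^{-1}$ circuits of
the tip.

We follow the quantum length measure of the frontier under the Loewner flow.
The driving function is a martingale forward in capacity time, when the whole
field is known. The length is a martingale backward in the clock $s$, when the
unexplored surface is known. Summation by parts joins the two descriptions into
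an exact identity at fixed $\gamma$ (Lemma~\ref{lem:transport}). This use of two
filtrations is reminiscent of the decomposition of Lyons--Zheng \cite{LZ}.

The identity contains a singular integral of quantum length against
$\cot\pi(x-W_t)$. In absolute value, the scales near the tip contribute an
amount of order $\gamma^{-2}$ to it. We remove them with a corrector. The
corrector is singular at the tip, and we can use it because length is created at
exactly the same rate on the two sides of the tip (Lemma~\ref{lem:ito}). The
remaining errors are controlled by moments of order $\gamma^{-2}$, the same
growing moments that govern the upper tail in \cite{FT}.

\subsection{Reading guide}

Section~\ref{sec:setup} fixes the normalization and lists the results we quote.
Section~\ref{sec:finite} is deterministic and proves the uniqueness statements
of Theorem~\ref{thm:det}. Section~\ref{sec:moments} contains the moment
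estimates and the two marginal LDPs. Section~\ref{sec:exact} derives the exact
transport identities, and Section~\ref{sec:limit} passes to the limit in them.
Section~\ref{sec:final} proves the three theorems. Existence in
Theorem~\ref{thm:det} and the identity \eqref{eq:identity} are obtained there
from the probabilistic argument.

\section{The quantum disk and its Brownian encoding}\label{sec:setup}

\subsection{Loewner chains on the cylinder}

For $\rho\in\mathcal N$ with time slices $\rho_t$, put
$V_t(w)=\int_\T\cot\pi(w-x)\,\rho_t(\mathrm dx)$. The function $-\im V_t$ is the
Poisson integral of $\rho_t$. The chain driven by $\rho$ consists of conformal
maps $g_t:D_t\to\Cy$ and their inverses $f_t$, where $g_0$ is the identity and
\[
 \partial_tg_t=V_t(g_t),\qquad \partial_tf_t=-f_t'V_t .
\]
We have $f_t(w)=w+it+o(1)$ at $i\infty$. The Schwarz lemma and the growth theorem
give
\begin{equation}\label{eq:height}
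 y\le\im f_t(x+iy)\le y+t+1 .
\end{equation}
The map $\rho\mapsto(f_t)$ is a homeomorphism onto its image, for locally uniform
convergence in $(t,w)$ \cite[Section~2]{APW}. In these units radial SLE$_\kappa$
is driven by $\rho_t=\delta_{W_t}$, where $W$ is a Brownian motion with variance
rate $2/\theta$. By \cite[Theorem~1.2]{APW} and a projective limit in time,
$\rho_\gamma$ satisfies an LDP with good rate function $\cS/4$.

\subsection{Geometric inputs and normalization}\label{sec:inputs}

Under $\PP^\circ$, let $h$ be a free boundary Gaussian free field on the disk
with mean zero on the circle, independent of $W$. Set
\[
 \sigma^\circ=\tfrac\gamma2h+\lambda\log|2\sin\pi w|,\qquad
 \varkappa=-4\lambda\log|1-z|-2\theta y .
\]
By the length and area measures of a field $v$ we mean the usual quantum length
and area of $2v/\gamma$. Let $Z$ be the total length of
$\sigma^\circ+\varkappa$, and define
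\[
 \sigma_\gamma=\sigma^\circ+\varkappa-\log Z,\qquad
 \mathrm d\PP=\frac{Z^{-1}}{\E^\circ[Z^{-1}]}\dd\PP^\circ .
\]
Under $\PP$, $2\sigma_\gamma/\gamma$ is the Liouville field with unit boundary
length and insertions $(Q-\frac\gamma4,0)$ and $(\frac{3\gamma}2,1)$, where
$Q=\frac2\gamma+\frac\gamma2$, written in cylinder coordinates
\cite[Section~2.2]{AY}.

Let $\nu_t$ and $\mu_t$ be the length and area measures of
$\sigma_\gamma\circ f_t+(1+\lambda)\log|f_t'|$. Define
$\sigma^\circ_t,\nu_t^\circ,\mu_t^\circ$ in the same way from $\sigma^\circ$. Then
\begin{equation}\label{eq:weyl}
 \nu_t=Z^{-1}e^{\varkappa\circ f_t}\nu_t^\circ,\qquad
 \mu_t=Z^{-2}e^{2\varkappa\circ f_t}\mu_t^\circ=(g_t)_*(\mu_\gamma|_{D_t}).
\end{equation}
Fix a smooth probability density $\varrho$ on $\Cy$ that depends only on $y$ and
is supported in $\{1\le y\le2\}$. Put
\[
 c_t=\sigma_t^\circ(\varrho),\qquad
 \bar\sigma_t=\sigma^\circ_t(W_t+\cdot)-c_t,
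\]
and let $\bar\nu_t,\bar\mu_t$ be the length and area measures of $\bar\sigma_t$.
We use four known facts.

\begin{enumerate}[label=(G\arabic*),leftmargin=*]
\item\label{G:sle} \emph{The curve} \cite{RS,Lawler}. For $\kappa>8$, $\eta$ is
continuous and space-filling. A point $w$ leaves $D_t$ at a time $t_w$ with
$\eta(t_w)=w$, and $g_t(w)\to W_{t_w}$ as $t\uparrow t_w$. The function $f_t(w)$
is continuous on $[0,\infty)\times\overline\Cy$, and $0\notin\overline{D_t}$ for
$t>0$.

\item\label{G:length} \emph{Quantum length} \cite{SW,AY}. Almost surely the
measures $\nu_t,\nu_t^\circ$ are defined for all $t$, with no atoms and full
support. An arc of $\partial D_t$ keeps its length until $\eta$ hits it. As long
as $\eta$ does not hit a given point of $\partial D_t$, the lengths of the two
arcs from the tip to that point have the same increments as the continuous
processes $L$ and $R$. Here $R$ corresponds to the side $x>W_t$.

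\item\label{G:mot} \emph{Radial mating of trees} \cite[Theorem~3.1]{AY}, with
the variance from \cite{ARS}. Under $\PP$, in the clock
$\tau_t=\mu_\gamma(\eta[0,t])$, $(L,R)$ is a Brownian motion with variance rates
$2/\sin\theta$ and correlation $-\cos\theta$, stopped when $1+L+R=0$. The
curve-decorated surface is the conformal welding of the cells traced in short
time intervals, and each cell is a function of the increments of $(L,R)$ over its
interval. In particular, the curve-decorated surface unexplored at a stopping
time is determined by its boundary length and the later increments, in a way that
commutes with scaling.

\item\label{G:stat} \emph{Stationarity} \cite[Theorem~5.1]{QLE}. Under
$\PP^\circ$, the law of $\omega_t=(\bar\sigma_t,\,W_{t+\cdot}-W_t)$ does not
depend on $t$.
\end{enumerate}

By \ref{G:mot}, $L+R$ and $(L-R)/2$ are independent with variance rates
$2\vartheta$ and $2/\vartheta$. This gives the law of $(\beta,\xi)$ stated after
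\eqref{eq:encoding}, and $\ell_\gamma=\exp(\beta_s-\vartheta s)$.

\section{Finite-energy matings}\label{sec:finite}

In this section $(\sigma,\rho)$ is a finite-energy surface, and
\[
 \sigma_t=\sigma\circ f_t+\log|f_t'|,\qquad
 \Lambda_t=\int_\T e^{\sigma_t}\dd x,\qquad n_t=e^{\sigma_t}|_\T/\Lambda_t .
\]
We use the Lebedev--Milin inequality \cite{OPS}: on every horizontal circle,
$\log\int e^v\le\int v+\cD(v)/4\pi$. We also use the bound
\begin{equation}\label{eq:sup}
 \|\rho_t\|_\infty\le1+\int_\T|\rho_x|\le1+\Big(\int_\T\rho_x^2/\rho\Big)^{1/2}.
\end{equation}

\subsection{Bounds along the Loewner chain}

\begin{lemma}[Regularity of the leaves]\label{lem:leaves}
Let $1\le r<\infty$.
\begin{enumerate}[label=(\roman*)]
\item The functions $f_t'$, $n_t$ and $1/n_t$ are bounded in $L^r(\T)$ uniformly
in $t$, and tend to $1$ in $L^r(\T)$ as $t\to\infty$. The function $f_t(w)$ is
continuous on $[0,\infty)\times\overline\Cy$.
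\item The map $(t,y)\mapsto e^{\sigma_t(\cdot+iy)}$ is continuous from
$[0,\infty)^2$ to $L^r(\T)$.
\item For $\Psi\in C_c(\overline\Cy)$,
\[
 \int_\Cy\Psi e^{2\sigma}\dd w
 =\int_0^\infty\!\!\int_\T\Psi(f_t(x))\,e^{2\sigma_t(x)}\rho_t(x)\dd x\dd t.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that $\psi=\log f_t'$ satisfies $\int_\Cy|\psi'|^2\le\cS(\rho)$.
This also follows from \cite{VW2}. Convolving $\rho_t$ with a Poisson kernel
decreases $\cS$, so by Fatou's lemma we may assume that $V_t$ and $f_t$ are
analytic across $\T$. We have $\partial_t\psi=-V\psi'-V'$. For holomorphic
$p_1,p_2$ decaying at infinity,
$\int_\Cy\bar p_1p_2'=\frac i2\int_\T\bar p_1p_2$. On $\T$ we have
$V'=\overline{V'}-2i\rho_x$, and $\int_\T\psi'V'=0$. Hence
\[
 \frac{\mathrm d}{\mathrm dt}\int_\Cy|\psi'|^2
 =\im\int_\T\overline{\psi'}(V\psi'+V')
 =-\int_\T\rho|\psi'|^2-2\int_\T\rho_x\re\psi'\le\int_\T\frac{\rho_x^2}\rho ,
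\]
which proves the bound.

Since $\psi$ has mean zero on circles, Lebedev--Milin bounds $f_t'$ in $L^r$ on
all circles. So the maps $f_t$ are uniformly H\"older up to $\T$, which gives
joint continuity, and $D_t\subset\{y\ge t-C\}$. Conformal invariance of $\cD$ shows
that $\cD(\sigma_t)$ is bounded and $\cD(\sigma\circ f_t)\to0$. Write
$f_t=f_{t_0}\circ f_{t_0,t}$, where $f_{t_0,t}$ is driven by $\rho_{t_0+\cdot}$.
Then $\log f_t'=(\log f_{t_0}')\circ f_{t_0,t}+\log f'_{t_0,t}$. The energy of
the first term tends to zero as $t\to\infty$, and that of the second is small
when $t_0$ is large. Thus $\cD(\log|f_t'|)+\cD(\sigma_t)\to0$, and Lebedev--Milin
gives (i).

The map $t\mapsto\sigma_t$ is continuous in distributions and locally bounded in
$H^1$ of each bounded strip. So its traces are continuous in $(t,y)$ with values
in $L^2(\T)$. Uniform exponential integrability gives (ii).

For $\eps>0$, each trajectory $g_t(w)$ with $\im w\ge\eps$ crosses height $\eps$
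exactly once. So $(t,x)\mapsto f_t(x+i\eps)$ is a locally Lipschitz bijection
onto $\{y\ge\eps\}$, with Jacobian $-|f_t'|^2\im V_t$. Change variables and let
$\eps\downarrow0$, using (ii) and \eqref{eq:sup}. This proves (iii).
\end{proof}

\subsection{Uniqueness}

The limit in Section~\ref{sec:limit} will be obtained in the following form.

\begin{definition}\label{def:mating}
Let $\cE(a,b)<\infty$. A finite-energy surface $(\sigma,\rho)$ is a
\emph{mating} of $(a,b)$ if there exist
\begin{itemize}
\item an increasing bijection $t=t(s)$ of $[0,\infty)$, locally absolutely
continuous together with its inverse, and
\item a continuous $P:[0,\infty)\times\R\to\R$, in $W^{1,1}$ on bounded sets,
with $P(0,0)=0$,
\end{itemize}
such that $\Lambda_{t(s)}=\ell(s)$ and
$\int_{P(s,\zeta)}^{P(s,\zeta')}n_{t(s)}\dd x=\zeta'-\zeta$ for all
$s,\zeta,\zeta'$, and such that almost everywhere
\begin{equation}\label{eq:mating}
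 P_s-\dot t\,V_t(P)=(-A+ib)P_\zeta .
\end{equation}
\end{definition}

The imaginary part of \eqref{eq:mating} reads $\dot t\rho_t(P)=bP_\zeta$, and
$P_\zeta=1/n_t(P)$.

\begin{proposition}[Uniqueness of matings]\label{prop:unique}
Let $(\sigma,\rho)$ be a mating of $(a,b)$. Then $F=f_{t(s)}(P)$ is the only
solution of \eqref{eq:beltrami}, and \eqref{eq:push} holds. Each of the pairs
$(a,b)$ and $(\sigma,\rho)$ determines the other.
\end{proposition}

\begin{proof}
\emph{$F$ is a solution.}
Let $\cE_s=\int_\T(a^2+b_\zeta^2)/b$. By Cauchy--Schwarz and \eqref{eq:sup},
\begin{equation}\label{eq:Ab}
 \|A(s)\|_\infty+\|b(s)\|_\infty\le C(1+\cE_s^{1/2}),\qquad
 \|A_\zeta(s)\|_{L^2}\le C(1+\cE_s).
\end{equation}
By Lemma~\ref{lem:leaves}, $P_\zeta$ is bounded in every $L^r(\T)$, and
composition with $P(s,\cdot)$ is bounded from $L^{2r}$ to $L^r$, uniformly in
$s$. The identity $\dot t\rho_t(P)=bP_\zeta$ and the theorem of M.~Riesz give
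$\|\dot tV_t(\cdot+i\eps)\|_{L^r}\le C_r\|b(s)\|_\infty$ for $\eps\ge0$ and
$1<r<\infty$. The derivatives of $f_t(P+i\eps)$ in $\zeta$ and $s$ are
\[
 f_t'(P+i\eps)P_\zeta\qquad\text{and}\qquad
 f_t'(P+i\eps)\big(P_s-\dot tV_t(P+i\eps)\big).
\]
They converge in $L^2$ on bounded sets as $\eps\downarrow0$, and
\eqref{eq:mating} gives $F_s=(-A+ib)F_\zeta$. The conditions on
$F_\zeta=(f_t'/n_t)(P)$ follow from Lemma~\ref{lem:leaves}(i). The map
$(s,\zeta)\mapsto(t,P)$ sends $\ell^2b\dd s\dd\zeta$ to
$e^{2\sigma_t}\rho_t\dd t\dd x$, so Lemma~\ref{lem:leaves}(iii) gives
\eqref{eq:push}.

\emph{There is no other solution.}
Let $G$ be the difference of two solutions. It is periodic in $\zeta$ and solves
the same linear equation. Expanding in Fourier series in $\zeta$ gives
\[
 \frac{\mathrm d}{\mathrm ds}\int_\T\im(\bar GG_\zeta)\dd\zeta
 =2\int_\T\im(\overline{G_s}G_\zeta)\dd\zeta=-2\int_\T b|G_\zeta|^2\dd\zeta .
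\]
The integral on the left vanishes at $s=0$ because $G(0,\cdot)$ is real. It is at
most $C\|G_\zeta\|_{L^2}^2$ in absolute value, so it tends to zero at infinity.
Therefore $bG_\zeta=0$ almost everywhere, and $G_s+AG_\zeta=0$.

Now $G_\zeta\in L^\infty_sL^2_\zeta$ solves the continuity equation with velocity
$A$, and $A\in L^1_{\loc}W^{1,2}_\zeta$ by \eqref{eq:Ab}. By the commutator lemma
of DiPerna--Lions \cite{DL}, $|\re G_\zeta|$ and $|\im G_\zeta|$ solve it too.
Their integrals over $\T$ are thus constant in $s$, and they tend to zero. Hence
$G_\zeta=0$, then $G_s=0$, and finally $G=0$.

\emph{Each pair determines the other.}
The pair $(a,b)$ determines $F$. The domain $D_{t(s)}$ is the unbounded component
of the complement of $F(s,\T)$, so $F$ determines $\rho$. It determines $\sigma$
by \eqref{eq:push}.

Conversely, fix $(\sigma,\rho)$. Integrating $b=\dot t\rho_t(P)/P_\zeta$ over $\T$
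gives $\mathrm ds/\mathrm dt=\int_\T\rho_tn_t^2\dd x$. This determines $t(s)$ and
$\ell(s)$. Two admissible functions $P^1,P^2$ then satisfy
$P^2(s,\zeta)=P^1(s,\zeta+c(s))$, where $c=\int_0^1(P^2-P^1)\dd\zeta$ is locally
absolutely continuous and $c(0)=0$. By \eqref{eq:mating},
$A^2(s,\zeta)=A^1(s,\zeta+c)-\dot c$. Both $A^i$ have mean zero, so $c=0$. Thus
$P$, $A$, $b$ and $a=A_\zeta+\dot\ell/\ell$ are determined.
\end{proof}

\section{Growing moments and the marginal principles}\label{sec:moments}

In Sections~\ref{sec:moments}--\ref{sec:limit} we omit the subscript $\gamma$
from random objects and mark their deterministic limits by a star. Constants $C$
do not depend on $\gamma$, but may depend on a time horizon $T$ or $S$ and a
height $H$.

\subsection{Moments of the chaos measures}

Let $p=\lfloor q/\theta\rfloor$, where $q>0$ is a sufficiently small absolute
constant, and let $\|\cdot\|_p$ be the norm of $L^p(\PP^\circ)$. For a measure $M$
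on $\T$ (with $d=1$) or on $\overline\Cy\cap\{y\le H\}$ (with $d=2$), put
$[M]=\sup_BM(B)/\operatorname{diam}(B)^{d-1/4}$, the supremum being over balls.

\begin{lemma}[Growing moments]\label{lem:moments}
The $\|\cdot\|_p$ norms of $[\bar\nu_t]$, $[\bar\mu_t]$, $Z$, $1/Z$ and
$\sup_{t\le T}e^{|c_t|}$ are at most $C$.
\end{lemma}

\begin{proof}
By \ref{G:stat} it suffices to treat $M=\bar\nu_0$ and $M=\bar\mu_0$. The mean
measure $m$ has density at most $C$ in the first case and $Cy^{-2\lambda}$ in the
second. The covariance $k$ of the exponentiated field is at most
$8\lambda\log(C/|w-w'|)$. We use the symmetrization familiar from mean-field
vortex systems \cite{CLMP}. Write
$\sum_{i<j}k(w_i,w_j)=\frac1p\sum_i\frac p2\sum_{j\ne i}k(w_i,w_j)$ and use
convexity of the exponential to get
\[
 \E^\circ[M(B)^p]=\int_{B^p}e^{\sum_{i<j}k(w_i,w_j)}\dd m^{\otimes p}
 \le m(B)\sup_{w\in B}\Big(\int_Be^{pk(w,\cdot)/2}\dd m\Big)^{p-1}.
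\]
For small $q$ this gives $\|M(B)\|_p\le C\operatorname{diam}(B)^{d-1/10}$.
Summing over dyadic cubes bounds $\|[M]\|_p$.

The function $\log|f_t'|$ integrates to zero against $\varrho$. By
\eqref{eq:height} and Koebe distortion, $\sup_{t\le T}|c_t|$ is therefore at most
$C$ times the $H^{-1}$ norm of $\sigma^\circ$ on a fixed relatively compact set.
This norm has Gaussian tails at scale $\sqrt\theta$, which gives the last bound.
Next, $Z\le Ce^{c_0}[\bar\nu_0]$; we decrease $q$ to allow for H\"older's
inequality. Finally $Z\ge Y/C$, where $Y$ is the total mass of the boundary chaos
of $\frac\gamma2h$, normalized to mean one. By \cite{Remy},
$\E^\circ[Y^{-p}]=\Gamma(1+p\lambda)\Gamma(1-\lambda)^p$.
\end{proof}

In particular, $\mathrm d\PP/\mathrm d\PP^\circ$ and its inverse have bounded
moments of every fixed order. By H\"older's inequality, an LDP under one of these
laws is an LDP under the other.

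\subsection{Conditioning on rare events}

An \emph{admissible conditioning} consists of a sequence $\gamma\downarrow0$ and
events $E_\gamma$ with $\liminf\theta\log\PP(E_\gamma)>-\infty$. We write
$\QQ=\PP(\,\cdot\mid E_\gamma)$. Under such a conditioning, ``converges'' means in
$\QQ$-probability and ``bounded'' means tight under $\QQ$. A family $Y^\eps$ is
\emph{negligible} if
$\lim_{\eps\downarrow0}\limsup_\gamma\QQ(|Y^\eps|>\delta)=0$ for all $\delta>0$.
We use the following facts repeatedly.

\begin{enumerate}[label=(R\arabic*),leftmargin=*]
\item\label{R:mom} H\"older's inequality gives $\QQ[Y^2]\le C\|Y\|_p^2$, because
$\PP(E_\gamma)^{-1/p}$ is bounded. Exponentially tight sequences are tight under
$\QQ$. A deterministic limit under $\QQ$ of a sequence that satisfies an LDP has
finite rate.

\item\label{R:mart} For a real continuous local $\PP$-martingale $M$ from zero,
\[
 \PP(\sup|M|\ge\delta,\ \langle M\rangle\le\theta v)\le2e^{-\delta^2/(2\theta v)}.
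\]
So $\sup|M|$ is bounded, or negligible, whenever $\langle M\rangle/\theta$ is. If
$\mathrm d\langle M\rangle\le C\theta\dd s$, then $M$ is exponentially tight in
the space of continuous paths.

\item\label{R:ext} A tight sequence in a Polish space can be made to converge to
a deterministic limit, by passing to a subsequence and a smaller admissible
conditioning. Indeed, condition on slowly shrinking balls around a point in the
support of a limit law. We always include such balls in $E_\gamma$ for the
convergences we assume, so these survive further conditioning.

\item\label{R:sub} An exponentially tight sequence in a Polish space has a
subsequence that satisfies an LDP with a good rate function
\cite[Lemma~4.1.23]{DZ}. Every point of finite rate is its limit under an
admissible conditioning, again given by slowly shrinking balls.
\end{enumerate}

Let $\mathcal H=\{v:\cD(v)<\infty,\ v(\varrho)=0\}$, with norm $\cD^{1/2}$. Under
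$\PP^\circ$ we have $\bar\sigma_t=\sqrt{2\theta}X+o(1)$, where $X$ is the standard
Gaussian field of $\mathcal H$ and the error is deterministic. So $\bar\sigma_t$
satisfies the Gaussian LDP in $H^{-1}_\loc$, with rate $\cD/4$ on $\mathcal H$.

\begin{lemma}[The chaos follows the field]\label{lem:chaos}
Fix $t$. If $\bar\sigma_t\to v$ under an admissible conditioning, then
$v\in\mathcal H$, $\bar\nu_t\to e^v\dd x$ weakly, and $\bar\mu_t\to e^{2v}\dd w$
weakly on $\{y\le H\}$.
\end{lemma}

\begin{proof}
The first claim is \ref{R:mom}. Let $M$ be either measure, let $d$ be as above,
and let $\phi$ be a bounded continuous test function. Choose functions in
$C_c^\infty(\Cy)$ whose span is dense in $\mathcal H^*$. Let $\Pi_N$ be the
orthogonal projection of $\mathcal H$ associated with the first $N$ of them. It
extends continuously to $H^{-1}_\loc$, and its range consists of functions smooth
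up to $\T$.

The conditional expectation of $M(\phi)$ given $\Pi_NX$ is the integral of $\phi$
against the mean measure, weighted by the normalized exponential of
$d\sqrt{2\theta}\,\Pi_NX$. It therefore converges to $\int\phi\,e^{d\,\Pi_Nv}$.
As $N\to\infty$ this tends to $\int\phi\,e^{dv}$, by Lebedev--Milin.

The gradient of $M(\phi)$ with respect to $X$ is
$d\sqrt{2\theta}\,\phi M\in\mathcal H^*$. The Gaussian Poincar\'e inequality in
$L^p$ \cite{Pisier}, applied conditionally, gives
\[
 \big\|M(\phi)-\E^\circ[M(\phi)\mid\Pi_NX]\big\|_p
 \le C\sqrt{p\theta}\,\Big\|\,|(1-\Pi_N)(\phi M)|_{\mathcal H^*}\Big\|_p .
\]
Measures with $[M]\le1$ have bounded energy for the kernel $|w-w'|^{-1/2}$. They
are thus bounded in $H^{-3/4}$, and the corresponding $\phi M$ form a relatively
compact subset of $\mathcal H^*$. The right-hand side is therefore at most
$\delta_N\|[M]\|_p$, with $\delta_N\to0$ independent of $\gamma$. Now apply
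Lemma~\ref{lem:moments} and \ref{R:mom}.
\end{proof}

\subsection{Estimates along the exploration}

For $u\in\R$ write $|u|$ for the distance from $u$ to $\Z$. Let $\hat\nu_t$ and
$\hat\nu_t^\circ$ be the measures $\nu_t$ and $\nu_t^\circ$ in the variable
$u=x-W_t\in(0,1)$. Thus $\bar\nu_t=e^{-c_t}\hat\nu^\circ_t$.

\begin{lemma}[Length and area near the frontier]\label{lem:frontier}
Under an admissible conditioning the following hold.
\begin{enumerate}[label=(\roman*)]
\item $\int_0^T\hat\nu_t(|u|^{-1/4})^2\dd t$ is bounded.
\item $\mu_0(y<\eps)+\int_0^T\mu_t\big(\one_{y<\eps}\dist(w,W_t)^{-1}\big)\dd t$
is negligible.
\item If $(\sigma,\rho)\to(\sigma^*,\rho^*)$, then
$\mu_0\to e^{2\sigma^*}\dd w$ weakly on $\{y\le H\}$, and
$\nu_t\to e^{\sigma_t^*}\dd x$ weakly for each fixed $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first control the weight in \eqref{eq:weyl}. Let $k(z)=(1-z)^{-1/8}$, and let
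$\hat f_t$ be $f_t$ in disk coordinates. It is a univalent self-map of the disk
fixing $0$. By the Schwarz lemma and a change of variables,
\[
 \int_{\mathbb D}|(k\circ\hat f_t)'|^2(1-|z|)^{1/2}
 \le\int_{\mathbb D}|k'|^2(1-|z|)^{1/2}<\infty .
\]
So $k\circ\hat f_t$ is bounded in $H^{1/4}(\T)$. The $H^{-1/4}(\T)$ norm of a
measure $M$ is at most $C[M]$, and $|k|\le2\re k$. Fatou's lemma along radii gives
$\nu_t^\circ(|k\circ\hat f_t|)\le C[\nu_t^\circ]$. At bounded heights,
$|e^{j\varkappa}-1|\le C\lambda|k|$ for $j=1,\dots,6$. Hence, for $t\le T$,
\begin{equation}\label{eq:weight}
 \nu_t^\circ\big(|e^{j\varkappa\circ f_t}-1|\big)\le C\lambda e^{c_t}[\bar\nu_t],
 \qquad
 \mu_0^\circ\big(\one_{y\le H}|e^{j\varkappa}-1|\big)
 \le C\lambda e^{2c_0}[\bar\mu_0].
\end{equation}

By Cauchy--Schwarz and \eqref{eq:weight},
$\hat\nu_t(|u|^{-1/4})\le CZ^{-1}e^{c_t}[\bar\nu_t]$. Lemma~\ref{lem:moments} and
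\ref{R:mom} give (i).

Covering $\{y<\eps\}$ by squares of side $\eps$, and subdividing dyadically near
the origin, gives
$\bar\mu_t(\one_{y<\eps}\dist(w,0)^{-3/2})\le C\eps^{1/4}[\bar\mu_t]$. By
H\"older's inequality, \eqref{eq:height} and \eqref{eq:weight}, the integrand in
(ii) is at most
\[
 CZ^{-2}\big(\eps^{1/4}e^{2c_t}[\bar\mu_t]\big)^{2/3}
 \big(e^{2c_0}[\bar\mu_0]\big)^{1/3},
\]
with $H=T+2$. The same bound with $t=0$ controls $\mu_0(y<\eps)$. This proves (ii).

Suppose that (iii) fails for some $t$. Condition on the failure, and use
\ref{R:ext} to make $W_t$ converge in $\T$, say to $x_0$. The maps $f_t$ converge
locally uniformly to $f_t^*$, so
\[
 \bar\sigma_t\to\sigma_t^*(x_0+\cdot)-\sigma^*_t(\varrho),\qquad
 c_t-\log Z\to\sigma_t^*(\varrho).
\]
Lemma~\ref{lem:chaos}, \eqref{eq:weyl} and \eqref{eq:weight} then give (iii), a
contradiction.
\end{proof}

\subsection{The two marginal principles}

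\begin{proposition}[Marginal LDPs]\label{prop:marginals}
The pair $(\sigma,\rho)$ satisfies an LDP with good rate function equal to
$(\cD+\cS)/4$ on finite-energy surfaces and to $+\infty$ elsewhere. The pair
$(a,b)$ satisfies an LDP with good rate function $\cE/4$.
\end{proposition}

\begin{proof}
We have $\sigma=\bar\sigma_0+\varkappa-\log\bar Z$ with $\bar Z=e^{-c_0}Z$. By
Lemma~\ref{lem:moments}, $(\bar\sigma_0,\log\bar Z)$ is exponentially tight. By
\ref{R:sub}, Lemma~\ref{lem:chaos} and \eqref{eq:weight}, every subsequential rate
function is finite only at points $(v,\log\int_\T e^v)$. By contraction it equals
$\cD(v)/4$ there. So the pair satisfies this LDP. Since $\varkappa\to0$, the LDP
for $\sigma$ follows by contraction, and $\rho$ is independent of $\sigma$.

By \cite{APW}, $b$ satisfies an LDP with rate $\frac14\iint b_\zeta^2/b$. By
\ref{R:mart}, $a$ is exponentially tight, also conditionally on $\xi$. Let $\phi$
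be a real finite linear combination of functions $\one_{[0,s]}e_j$. Given $\xi$,
the variable $a(\phi)$ is Gaussian, and
\[
 \theta\log\E[e^{a(\phi)/\theta}\mid\xi]=(\vartheta/\theta)\,b(\phi^2).
\]
So whenever $b\to b^*$, the G\"artner--Ellis theorem and a projective limit give
an LDP for the conditional laws of $a$. Its rate at $a^*$ is
\[
 \sup_\phi\{a^*(\phi)-b^*(\phi^2)\}=\frac14\iint\frac{(a^*)^2}{b^*}.
\]
This function is jointly lower semicontinuous, so the two rates add
\cite[Theorem~2.3]{Chaganty}.
\end{proof}

\section{Exact transport identities}\label{sec:exact}

In this section $\gamma$ is fixed. Let $\mathcal F_t$ be generated by $h$ and
$W|_{[0,t]}$. Then $W$ is an $\mathcal F$-Brownian motion under both $\PP$ and
$\PP^\circ$. The relative position $u=g_t(w)-W_t$ of a boundary point satisfies
$\mathrm du=\cot(\pi u)\dd t-\mathrm dW$ until the point is hit. Its generator and
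scale function are
\[
 \cL=\theta^{-1}\partial_u^2+\cot(\pi u)\partial_u,\qquad
 \mathfrak s(u)=\int_0^u(\sin\pi v)^{-\lambda}\dd v .
\]

\subsection{An It\^o formula for quantum length}

Fix a smooth $\chi_0$ on $[0,1]$ equal to $1$ on $[0,\frac18]$ and to $0$ on
$[\frac14,1]$. Put $k_+=\chi_0\mathfrak s$ and $k_-(u)=k_+(1-u)$. Let $\mathcal K$
be the class of functions $K_0+c(k_+-k_-)$, where $c$ is a constant and
$K_0\in C^1[0,1]$ has a bounded, piecewise continuous second derivative.

\begin{lemma}[It\^o formula]\label{lem:ito}
For $K\in\mathcal K$, on compact subintervals of $(0,\infty)$,
\begin{equation}\label{eq:ito}
 \mathrm d\hat\nu_t(K)=K(0)\dd R+K(1)\dd L+\hat\nu_t(\cL K)\dd t
 -\hat\nu_t(K')\dd W .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: regular test functions.}
Suppose that $K$ is constant near each endpoint. Cut time by stopping times into
intervals on which $t$ and $W$ vary little. On each interval, the frontier
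consists of a middle arc that is not hit and two arcs next to the tip on which $K$
is constant. By \ref{G:length}, the middle arc carries a fixed measure, and the
other two arcs have length increments $\mathrm dR$ and $\mathrm dL$. It\^o's
formula for each point of the middle arc and stochastic Fubini give
\eqref{eq:ito}, starting from time zero. In particular $\hat\nu_t$ is weakly
continuous on $[0,\infty)$. If $K$ vanishes near the endpoints, the same argument
applies to $\hat\nu^\circ_t$.

For general $K_0$, choose approximations that equal $K_0(0)$ on $[0,r]$, $K_0(1)$
on $[1-r,1]$, and $K_0$ on $[2r,1-2r]$, with first derivative $O(1)$ and second
derivative $O(1/r)$. The error in the drift is at most a constant times
$\int\hat\nu_t(|u|^{-1}\one_{|u|<2r})\dd t$. By \ref{G:stat},
\begin{equation}\label{eq:mean}
 \E^\circ\bar\nu_t(\mathrm du)=c_\gamma(\sin\pi u)^\lambda\dd u ,
\end{equation}
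and this measure integrates $|u|^{-1}$. By \ref{G:sle}, the density of $\hat\nu_t$
with respect to $\bar\nu_t$ is bounded on compact subintervals of $(0,\infty)$. So
the drift error tends to zero with $r$. The other errors tend to zero by dominated
convergence.

\emph{Step 2: the two creation terms.}
Let $\Phi$ be smooth and convex, with $\Phi=0$ on $[0,1]$ and $\Phi(v)=v-2$ for
$v\ge3$. Put
\[
 k_{+,r}=\chi_0\,r\Phi(\mathfrak s/r),\qquad
 \psi_r^+=\theta^{-1}r^{-1}\Phi''(\mathfrak s/r)(\mathfrak s')^2\ge0,
\]
and define $k_{-,r}$ and $\psi_r^-$ by reflection. As $r\downarrow0$, the
functions $k_{\pm,r}$ and $\cL k_{\pm,r}-\psi^\pm_r$ converge uniformly to $k_\pm$
and $\cL k_\pm$. The derivatives $k_{\pm,r}'$ converge pointwise and are
$O(|u|^{-\lambda})$. The support of $\psi_r^\pm$ shrinks to an endpoint, and
$\int\psi_r^\pm(\sin\pi u)^\lambda\dd u=1/\theta$.

Apply Step 1 to $\hat\nu_t^\circ(k_{\pm,r})$. By Lemma~\ref{lem:moments} and
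dominated convergence, all other terms converge in $L^2(\PP^\circ)$, so
\[
 \int_0^t\hat\nu_v^\circ(\psi_r^\pm)\dd v\longrightarrow C_t^\pm
 \qquad\text{in }L^2(\PP^\circ).
\]
The processes $C^\pm$ are nondecreasing. They are continuous, because
$\hat\nu_t^\circ(k_\pm)$ is a locally uniform limit of continuous processes. Put
$\bar C^\pm=\int e^{-c}\dd C^\pm$. Since $c_t$ is continuous and
$\sup_{t\le T}e^{|c_t|}$ has a finite fourth moment, we also have
$\int_0^t\bar\nu_v(\psi_r^\pm)\dd v\to\bar C_t^\pm$ in $L^1(\PP^\circ)$.

\emph{Step 3: the creation terms are equal.}
We use the standard argument that an additive functional is determined by its
Revuz measure. Let $G(\omega)$ be bounded, measurable, and continuous in the
field. For $v<t$ we have $G(\omega_t)=\tilde G(\omega_v)$, where $\tilde G$ has
the same properties. By \ref{G:stat}, \eqref{eq:mean} and Girsanov's theorem,
\[
 \E^\circ[\bar\nu_v(\psi_r^\pm)G(\omega_t)]
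 =c_\gamma\int_0^1\psi_r^\pm(u)(\sin\pi u)^\lambda\,
 \E^\circ[\tilde G(\bar\sigma_0+\Sigma_u,W)]\dd u,
\]
where $\Sigma_u$ is the covariance of $\bar\sigma_0$ with its boundary value at
$u$. The function $\Sigma_u$ has the same limit in $H^{-1}_\loc$ as $u\downarrow0$
and as $u\uparrow1$. So the two signs give the same limit as $r\downarrow0$.

Integrating in $v$ shows that the increments of $\bar C^+-\bar C^-$ before time
$t$ have conditional mean zero given $\omega_t$. The increments after time $t$,
and all later $\omega_{t'}$, are functions of $\omega_t$. In reversed time,
$\bar C^+-\bar C^-$ is therefore a continuous martingale of finite variation. It
vanishes, and $C^+=C^-$.

\emph{Step 4: the singular test function.}
By \ref{G:sle}, $\varkappa(f_t(W_t+u))$ is continuous in $(t,u)$ for $t>0$. By
\eqref{eq:weyl}, on compact subintervals of $(0,\infty)$,
\[
 \int\hat\nu_t(\psi_r^+-\psi_r^-)\dd t\longrightarrow
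 Z^{-1}\int e^{\varkappa(\eta(t))}\dd(C^+-C^-)=0
\]
in probability. Apply Step 1 to $k_{+,r}-k_{-,r}$ and let $r\downarrow0$.
\end{proof}

\subsection{Normalized length and backward integrals}

From now on we view each process as a function of either clock, $t=t(s)$ or $s$.
Put $n_t=\nu_t/\ell$ and $\hat n_t=\hat\nu_t/\ell$. Define the increasing
homeomorphism $P(s,\cdot)$ of $\R$ by
\begin{equation}\label{eq:P}
 P(s,\xi_s)=W_{t(s)},\qquad
 n_{t(s)}\big([P(s,\zeta),P(s,\zeta')]\big)=\zeta'-\zeta .
\end{equation}
It parametrizes the frontier by normalized length, with the tip at $\xi_s$.

Let $\mathcal G_s$ be generated by the increments of $(\beta,\xi)$ after time $s$.
By \ref{G:mot}, these increments determine the unexplored curve-decorated surface
up to scale. So for $s\le S$, the measure $\hat n_{t(s)}$ and the increment
$W_{t(S)}-W_{t(s)}$ are $\mathcal G_s$-measurable.

For a bounded continuous $\mathcal G$-adapted process $U$, the backward It\^o
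integral $\int U\bd\beta$ is the limit of right-endpoint Riemann sums. Read
backward from time $S$, it is a martingale with quadratic variation
$2\vartheta\int|U|^2\dd s$. We also allow factors $e_j(W)$ or $e_j(\xi)$ in the
integrand. They become $\mathcal G$-adapted once the \emph{phase} $e_j(W_{t(S)})$
or $e_j(\xi_S)$ is taken out of the integral. For integrands $\phi(s,\xi_s)$ the
backward and forward integrals agree, because $\xi$ is independent of $\beta$.

\begin{lemma}[Transport identities]\label{lem:transport}
The following hold on compact subintervals of $(0,\infty)$. If $K\in\mathcal K$
vanishes at $0$ and $1$, and $\alpha=2\pi ij$, then
\begin{multline}\label{eq:normalized}
 \mathrm d\big[e_j(W)\hat n(K)\big]
 =e_j(W)\Big\{\hat n\big(\cL K-2\theta^{-1}\alpha K'
   +\theta^{-1}\alpha^2K\big)\dd t\\
 +\hat n(\alpha K-K')\dd W-\hat n(K)\bd\beta\Big\}.
\end{multline}
If $\phi=e_j$ or $\phi(x)=x$, then
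$\Gamma_s(\phi)=\int_0^1\phi(P(s,\zeta))\dd\zeta$ satisfies
\begin{equation}\label{eq:transport}
 \mathrm d\Gamma(\phi)=\hat n\big(\phi'(W+u)\cot\pi u\big)\dd t+U(\phi)\bd\beta,
\end{equation}
where
$U(\phi)=\frac12\phi(W)+\frac12\phi(W+1)-\hat n(\phi(W+u))$.
\end{lemma}

\begin{proof}
Take a uniform partition $(s_k)$ of a time interval, and write $\Delta$ for the
increment over $[s_k,s_{k+1}]$. For any process $Y$,
\begin{equation}\label{eq:abel}
 \Delta\Big(\frac Y\ell\Big)=\frac{\Delta Y}{\ell_{s_k}}
 -\Big(\frac Y\ell\Big)_{s_{k+1}}\frac{\Delta\ell}{\ell_{s_k}} .
\end{equation}
The times $t(s_k)$ are $\mathcal F$-stopping times, and $\ell$ is continuous and
$\mathcal F$-adapted. If $Y$ is an $\mathcal F$-semimartingale, the sum of the
first terms therefore converges to the forward integral $\int\ell^{-1}\dd Y$.

The ratio $\Delta\ell/\ell_{s_k}=e^{\Delta\beta-\vartheta\Delta s}-1$ is
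independent of $\mathcal G_{s_{k+1}}$. It differs from $\Delta\beta$ by a centered
variable of variance $O((\Delta s)^2)$. If $Y/\ell$ is bounded, continuous and
$\mathcal G$-adapted up to a phase, the sum of the second terms converges to
$-\int(Y/\ell)\bd\beta$.

Both conditions hold for $Y=e_j(W)\hat\nu(K)$. Lemma~\ref{lem:ito} and the product
rule give \eqref{eq:normalized}.

Take $K=e_j-1$. The left side of \eqref{eq:normalized} is then
$\mathrm d\Gamma(e_j)-\mathrm de_j(W)$. On the right,
\[
 \cL K-2\theta^{-1}\alpha K'+\theta^{-1}\alpha^2K
 =e_j'\cot\pi u-\theta^{-1}\alpha^2,\qquad \alpha K-K'=-\alpha .
\]
The two constant terms contribute exactly $-\mathrm de_j(W)$. This proves
\eqref{eq:transport} for $\phi=e_j$.

Finally take $Y=\hat\nu(u-\frac12)$. Lemma~\ref{lem:ito} gives
$\mathrm dY=\frac12\dd(L-R)+\hat\nu(\cot\pi u)\dd t-\ell\dd W$. The sums
$\sum\Delta(L-R)/(2\ell_{s_k})$ converge to the increment of $\xi$. So
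\eqref{eq:abel} yields
\[
 \mathrm d(Y/\ell+W-\xi)=\hat n(\cot\pi u)\dd t-(Y/\ell)\bd\beta .
\]
By \eqref{eq:P}, $\int_0^1P\dd\zeta=Y/\ell+W-\xi+\frac12$. This proves
\eqref{eq:transport} for $\phi(x)=x$.
\end{proof}

Since $\Gamma(\phi)$ and the backward integral are continuous at $s=0$,
\eqref{eq:transport} also holds from time zero, with the drift read as an improper
integral.

\section{Convergence of the transport identities}\label{sec:limit}

Throughout this section we fix an admissible conditioning under which
\[
 (\sigma,\rho,a,b)\longrightarrow(\sigma^*,\rho^*,a^*,b^*).
\]
By Proposition~\ref{prop:marginals} and \ref{R:mom}, both limiting pairs have
finite energy. Starred symbols denote the objects built from them in
Sections~1 and~\ref{sec:finite}.

\begin{proposition}[Identification of the limit]\label{prop:limit}
The surface $(\sigma^*,\rho^*)$ is a mating of $(a^*,b^*)$. After a further
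admissible conditioning along a subsequence, \eqref{eq:curve} holds with the
corresponding map $F$.
\end{proposition}

\subsection{Area and clocks}

\begin{lemma}[Area near the tip]\label{lem:area}
For $\phi\in C_c^\infty([0,\infty)\times\T)$ and $\Psi\in C_b(\overline\Cy)$,
\[
 \int\phi(t,W_t)\Psi(\eta(t))\dd\tau_t\longrightarrow
 \iint\phi(t,x)\Psi(f_t^*(x))\,e^{2\sigma_t^*(x)}\rho_t^*(x)\dd x\dd t .
\]
\end{lemma}

\begin{proof}
Let $\chi$ be smooth, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$.
Put $\Phi(t,w)=\phi(t,x)\chi(y/\eps)$. For each $w$, integrate the derivative of
$\Phi(t,g_t(w))$ up to time $t_w$. Then integrate against $\Psi\mu_0$. By
\ref{G:sle}, the left side of the lemma equals
\[
 \mu_0\big(\Psi\Phi(0,\cdot)\big)+\int\mu_t\Big((\Psi\circ f_t)
 \big[\Phi_t+\Phi_x\re\cot\pi(w-W_t)+\Phi_y\im\cot\pi(w-W_t)\big]\Big)\dd t .
\]
By Lemma~\ref{lem:frontier}(ii), all terms except the one with $\Phi_y$ are
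negligible.

That term is supported in $\{\eps/2\le y\le\eps\}$. The maps $f_t$ converge
locally uniformly, and $\mu_0\to e^{2\sigma^*}\dd w$. Hence
$\mu_t\to e^{2\sigma_t^*}\dd w$ vaguely in $\Cy$, locally uniformly in $t$. Since
$\rho\to\rho^*$, the term converges to
\[
 \iint(\Psi\circ f_t^*)\,\phi\,\eps^{-1}\chi'(y/\eps)\,\im V_t^*\,
 e^{2\sigma_t^*}\dd w\dd t .
\]
Let $\eps\downarrow0$, using Lemma~\ref{lem:leaves} and \eqref{eq:sup}.
\end{proof}

\begin{lemma}[Clocks]\label{lem:clocks}
Locally uniformly in $t$, the length $\ell$ converges to $\Lambda_t^*$, and
\[
 s(t)\longrightarrow s^*(t)=\int_0^t\!\!\int_\T\rho_v^*(n_v^*)^2\dd x\dd v .
\]
The function $s^*$ is a bijection of $[0,\infty)$ whose inverse $t^*$ is locally
absolutely continuous. Moreover $\Lambda^*_{t^*(s)}=\ell^*(s)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:area}, $\tau_t$ converges locally uniformly to a continuous
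function. As a function of $\tau$, the length is a stopped Brownian motion with
variance rate $2\vartheta$, so it is tight by \ref{R:mart}. Thus $\ell$ is
asymptotically equicontinuous in $t$. It converges for each fixed $t$ by
Lemma~\ref{lem:frontier}(iii), and hence locally uniformly. The limit $\Lambda^*$
is continuous and positive, so $s(t)=\int\ell^{-2}\dd\tau\to s^*(t)$.

By Cauchy--Schwarz and Lemma~\ref{lem:leaves}(i),
\[
 1\le\int_\T\rho^*(n^*)^2\int_\T\rho^*(n^*)^{-2}\le C\|\rho_t^*\|_\infty\,\dot s^*.
\]
So $\dot s^*>0$ almost everywhere. By \eqref{eq:sup}, $\|\rho_t^*\|_\infty\le2$
outside a set of times of finite measure, so $s^*$ is unbounded. The last claim
follows from $\log\ell=\beta_s-\vartheta s$ and $\beta_s=a(\one_{[0,s]})$.
\end{proof}

\subsection{The singular part of the drift}

\begin{lemma}[Principal value]\label{lem:pv}
For $\phi=e_j$ or $\phi(x)=x$, and for every $S$, the family
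\[
 \sup_{0<s<s'\le S}\Big|\int_{t(s)}^{t(s')}
 \hat n_t\big(\phi'(W_t+u)\cot(\pi u)\one_{|u|<\eps}\big)\dd t\Big|
\]
is negligible.
\end{lemma}

\begin{proof}
Put $N_t=\hat n_t(|u|^{-1/4})$. By Lemmas~\ref{lem:frontier}(i) and
\ref{lem:clocks}, both $t(S)$ and $\int_0^{t(S)}N_t^2\dd t$ are bounded. Replacing
$\phi'(W+u)$ by $\phi'(W)$ changes the integrand by $O(\eps^{1/4}N_t)$. Since
$\phi'(W)$ is a multiple of some $e_j(W)$, it suffices to treat
$\int e_j(W)\hat n(\cot(\pi u)\one_{|u|<\eps})\dd t$.

For $\eps<\frac18$ define the corrector on $(0,\frac12]$ by
\[
 K(u)=\chi_0(u)\int_0^{u\wedge\eps}
 \Big[1-\Big(\frac{\sin\pi\eps}{\sin\pi v}\Big)^\lambda\Big]\dd v,
\]
and extend it by $K(1-u)=-K(u)$. Near $0$ it equals
$u-(\sin\pi\eps)^\lambda\mathfrak s(u)$, so $K\in\mathcal K$. We have
$x^\lambda-1\le C\lambda x^{1/4}$ for $x\ge1$, and therefore
\[
 |K|\le C\theta\eps,\qquad |K'|\le C\theta\eps^{1/4}|u|^{-1/4},\qquad
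 \cL K=\cot(\pi u)\one_{|u|<\eps}+O(\eps).
\]
Insert $K$ in \eqref{eq:normalized}. The left side has increments
$O(\theta\eps)$. The drift is the integrand we want, up to $O(\eps^{1/4}N_t)$. The
forward martingale has quadratic variation at most
$C\theta\eps^{1/2}\int N_t^2\dd t$. The backward martingale has quadratic
variation at most $C\theta^3\eps^2$. Both are negligible by \ref{R:mart}.
\end{proof}

\subsection{The limiting equation}

\begin{proof}[Proof of Proposition~\ref{prop:limit}]
Let $\phi$ be $e_j$ or the identity function.

\emph{Step 1: the parametrizations converge.}
By \eqref{eq:transport}, $\Gamma(\phi)-\Gamma_0(\phi)$ is a sum of three terms. The
first is negligible by Lemma~\ref{lem:pv}. The second is the part of the drift with
$|u|\ge\eps$, which is Lipschitz in $t$ with constant $C/\eps$. The third is a phase
times a backward martingale with bounded integrand. By Lemma~\ref{lem:clocks} and
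\ref{R:mart}, $\Gamma(\phi)$ is tight in $C([0,\infty))$.

Since $\Gamma(e_j)=n(e_j)$, Lemma~\ref{lem:frontier}(iii) now shows that
$n_t\to n_t^*\dd x$ weakly, locally uniformly in $t$. By \ref{R:ext} we may assume
that $\int_0^1P\dd\zeta$ also converges to a deterministic continuous function.
The map $P(s,\cdot)$ is determined by $n_{t(s)}$ and by this integral, and $n_t^*$
is positive almost everywhere. Hence $P$ converges uniformly on each
$[0,S]\times\R$ to a continuous function $P^*$. It satisfies $P^*(0,0)=0$ and
$\int_{P^*(s,\zeta)}^{P^*(s,\zeta')}n^*_{t^*(s)}\dd x=\zeta'-\zeta$. By
\eqref{eq:P}, uniformly in $s\le S$,
\begin{equation}\label{eq:tip}
 W_{t(s)}=P^*(s,\xi_s)+o(1).
\end{equation}
Let $\Xi^*(s,\cdot)$ be the inverse of $P^*(s,\cdot)$.

\emph{Step 2: the occupation measure.}
The measure $b$ is the image of $\ell^{-2}\dd\tau$ under $t\mapsto(s(t),\xi)$. By
Lemmas~\ref{lem:area} and \ref{lem:clocks} and by \eqref{eq:tip}, $b^*$ is the
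image of $\rho^*(n^*)^2\dd x\dd t$ under $(t,x)\mapsto(s^*(t),\Xi^*(s^*(t),x))$.
That is,
\[
 b^*P^*_\zeta=\dot t^*\rho^*_{t^*}(P^*),
\]
which is the imaginary part of \eqref{eq:mating}.

\emph{Step 3: the drift.}
For fixed $\eps$, the part of the drift with $|u|\ge\eps$ converges, because the
distribution functions of $n_t$ converge uniformly and $\rho\to\rho^*$. Its limit
is $\iint\phi'n_t^*\,H^\eps\rho_t^*\dd x\dd t$, where $H^\eps$ is convolution with
$\cot(\pi u)\one_{|u|\ge\eps}$. As $\eps\downarrow0$,
$H^\eps\rho_t^*\to\re V_t^*$ in $L^2_\loc$. By Lemma~\ref{lem:pv}, the full drift
on $[0,S]$ converges to
\[
 \int_0^S\!\!\int_\T\phi'(P^*)\,\dot t^*\re V^*_{t^*}(P^*)\dd\zeta\dd s .
\]

\emph{Step 4: the current.}
By Step 1, $U_s(\phi)=U^*(s,\xi_s)+o(1)$ uniformly in $s\le S$. After an
integration by parts, the limiting function is
\[
 U^*(s,\zeta)=-\int_0^1\big(\tfrac12-v\big)\,
 \partial_v\big[\phi(P^*(s,\zeta+v))\big]\dd v .
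\]
It is continuous, and periodic in $\zeta$. We claim that
\begin{equation}\label{eq:current}
 \int_0^SU(\phi)\bd\beta\longrightarrow\int_0^S\!\!\int_\T U^*a^*\dd\zeta\dd s
 =-\int_0^S\!\!\int_\T\phi'(P^*)P_\zeta^*A^*\dd\zeta\dd s .
\end{equation}
The equality holds because
$A^*(s,\zeta)=\int_0^1(\frac12-v)\,a^*(s,\zeta-v)\dd v$.

To prove the convergence, approximate $U^*$ uniformly within $\delta$ by a
trigonometric polynomial $U^\delta$ in $\zeta$ whose coefficients are step
functions of $s$. Since $a\to a^*$, we have $a(U^\delta)\to a^*(U^\delta)$. The
difference $U_s(\phi)-U^\delta(s,\xi_s)$ is a finite sum $\sum_iz_iH_i(s)$, where
the $H_i$ are bounded and $\mathcal G$-adapted and the $z_i$ are random phases.
With $\QQ$-probability tending to one, this sum is at most $2\delta$ in absolute
value on $[0,S]$.

Replace $(z_i)$ by the nearest point $(z_i')$ of a fine finite net. This changes
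the integral by an arbitrarily small amount, since each $\int H_i\bd\beta$ is
bounded by \ref{R:mart}. For every fixed point of the net,
$\int\sum_iz_i'H_i\bd\beta$ is a martingale in reversed time. By \ref{R:mart} and
a union bound over the net, the integral at the selected point is at most
$C\delta$ with $\QQ$-probability tending to one. Here $C$ does not depend on
$\delta$. Letting $\delta\downarrow0$ proves \eqref{eq:current}.

\emph{Step 5: the equation.}
Put $Y=\dot t^*\re V^*_{t^*}(P^*)-A^*P_\zeta^*$, which is integrable on bounded
sets. Steps 3 and 4 show that
\[
 \frac{\mathrm d}{\mathrm ds}\int_0^1\phi(P^*)\dd\zeta=\int_0^1\phi'(P^*)Y\dd\zeta .
\]
For each of our functions $\phi$, the integral on the left differs by a constant
from $-\int_0^1\phi'\,\Xi^*\dd x$. The derivatives $\phi'$ span the trigonometric
polynomials. Hence $\Xi^*$ is in $W^{1,1}$ on bounded sets, with
$\Xi^*_s=-n^*\,Y\circ\Xi^*$.

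Let $\varphi\in C_c^\infty(\R)$ have primitive $\Phi$. Locally in $s$, the
integral $\int\varphi P^*\dd\zeta$ differs by a constant from
$-\int\Phi(\Xi^*)\dd x$, taken over a large fixed interval. So its derivative in
$s$ is $\int\varphi Y\dd\zeta$. Thus $P^*_s=Y$, which is the real part of
\eqref{eq:mating}. Together with Step 2 and Lemma~\ref{lem:clocks}, this verifies
Definition~\ref{def:mating}.

Finally, by Lemma~\ref{lem:area}, the image of $\mathrm d\tau$ under
$t\mapsto(t,W_t,\eta(t))$ converges to a measure carried by $\{w=f_t^*(x)\}$. By
\eqref{eq:height}, $\eta[0,T]$ stays in a fixed compact set. Hence
\[
 \int_0^T\dist(\eta(t),f_t^*(W_t))\dd\tau_t\longrightarrow0 .
\]
Lemma~\ref{lem:clocks}, \eqref{eq:tip} and the continuity of $f^*$ turn this into
\eqref{eq:curve}.
\end{proof}

\section{From convergence to the LDP}\label{sec:final}

We now restore the subscript $\gamma$.

\begin{proof}[Proof of Theorems~\ref{thm:det} and \ref{thm:ldp}]
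Take any sequence $\gamma\downarrow0$. By Proposition~\ref{prop:marginals}, the
quadruple $(\sigma_\gamma,\rho_\gamma,a_\gamma,b_\gamma)$ is exponentially tight.
By \ref{R:sub}, it satisfies an LDP with some good rate function $J$ along a
subsequence. By \ref{R:sub} and Proposition~\ref{prop:limit},
$J(\sigma,\rho,a,b)$ is finite only if $(\sigma,\rho)$ is a mating of $(a,b)$. The
contraction principle and uniqueness of rate functions give
\[
 \inf_{\sigma,\rho}J=\tfrac14\cE(a,b),\qquad
 \inf_{a,b}J=\tfrac14\big(\cD(\sigma)+\cS(\rho)\big),
\]
the second for every finite-energy surface.

The first formula shows that every pair with $\cE(a,b)<\infty$ has a mating. The
second shows that every finite-energy surface is a mating of some pair. By
Proposition~\ref{prop:unique}, the relation is a bijection, it is described by the
unique solution of \eqref{eq:beltrami}, and it is the map $\mathsf M$. Each
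infimum is therefore attained at a single point, the point on the graph of
$\mathsf M$. This proves \eqref{eq:identity} and shows that $J=I$. Since $I$ does
not depend on the subsequence, the LDP holds as $\gamma\downarrow0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:curve}]
The energy is finite by \ref{R:mom}. Suppose that one of the asserted convergences
fails along a sequence. Conditioning further on the failure is admissible. By
\ref{R:mom} and \ref{R:ext}, we may then assume that $(\sigma_\gamma,\rho_\gamma)$
converges to a deterministic limit. By Propositions~\ref{prop:limit} and
\ref{prop:unique}, this limit is $\mathsf M(a,b)$, and \eqref{eq:curve} holds after
a further conditioning. The area measure converges by
Lemma~\ref{lem:frontier}(iii). This is a contradiction.
\end{proof}

\subsection{The smooth case}

If $b=1$ and $a$ depends only on $s$, then $A=0$ and $F=\zeta+is$. The leaves are
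horizontal circles, and $\sigma(x+iy)=\int_0^ya$. For general smooth data, the
metric \eqref{eq:metric} is obtained by mating two explicit diffusions.

\begin{corollary}
Let $a$ and $b>0$ be smooth, with $\int_\T b\dd\zeta=1$ for all $s$ and
$(a,b)=(0,1)$ for large $s$. Change the law of $(\xi,\beta)$ by Girsanov's theorem
so that
\[
 \mathrm d\xi=\frac1\vartheta\,\frac{b_\zeta}{b}(s,\xi)\dd s
   +\sqrt{2/\vartheta}\dd B,\qquad
 \mathrm d\beta=\frac ab(s,\xi)\dd s+\sqrt{2\vartheta}\dd B',
\]
where $B$ and $B'$ are independent standard Brownian motions. Then the conclusions
of Theorem~\ref{thm:curve} hold in probability under the new law. In this sense
the mated surfaces converge to the Riemannian cylinder \eqref{eq:metric}.
\end{corollary}

\begin{proof}
Apply It\^o's formula to $\vartheta\phi(s,\xi_s)$. It shows that every limit point
of $b_\gamma$ is, at almost every time, invariant for
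$\partial_\zeta^2+(b_\zeta/b)\partial_\zeta$. So $b_\gamma\to b$, and then
$a_\gamma\to a$. The new law has relative entropy $O(1/\theta)$ with respect to
$\PP$. By the entropy inequality, events whose new probability stays bounded below
have $\PP$-probability at least $e^{-C/\theta}$. If a conclusion failed, we could
intersect the failure event with slowly shrinking neighborhoods of $(a,b)$ and
contradict Theorem~\ref{thm:curve}.
\end{proof}

\end{document}
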